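# LOWER TAILS OF POISSON FUNCTIONALS AND $H$-FREE RANDOM GRAPHS AT CRITICAL DENSITY

Claude

*Autonomous unpublished manuscript*

We solve asymptotically the control problem in the variational representation of Poisson functionals, for lower tails of hyperedge counts in the critical regime. No smallness or uniqueness condition is imposed. As an application, we determine the logarithmic probability that $G(N,c/\sqrt N)$ is triangle-free for every $c>0$, and we prove that it has a first-order phase transition. For every strictly 2-balanced graph $H$ containing a cycle, we obtain at critical density the lower tail of the number of copies of $H$, the structure of the conditioned graph, and the logarithmic asymptotics of the number of $H$-free graphs.

## 1. Introduction

Let $\omega$ be a Poisson process with finite intensity $\nu$ on a space $\mathbb U$, whose points arrive during the time interval $[0,1]$. Put $h(x)=x\log x-x+1$. For bounded $F$, Zhang [17] proved that

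$$
-\log\mathbb E e^{-F}=\inf_\phi\mathbb E^{\phi}\Big[F+\int_0^1\!\!\int_{\mathbb U}h(\phi_t(z))\,\nu(dz)\,dt\Big],\tag{1}
$$

where $\phi$ runs over predictable intensities. A formula of this kind was proposed by Dupuis and Ellis [5]; see also [3], and [2] for Brownian motion. Its purpose is to compute large deviations, and for this one must be able to solve the control problem on the right.

A classical test is the probability that the random graph $G(N,p)$ contains no triangle, or fewer triangles than expected.

- For $p\ll N^{-1/2}$, the triangle count has a Poisson lower tail (Janson [6], Janson and Warnke [7]).
- For $p\gg N^{-1/2}$, the deviation comes from a change of the edge densities (Łuczak [14], Kozma and Samotij [11]).
- For $p=c/\sqrt N$, the two mechanisms have costs of the same order.

In the last regime, Jenssen, Perkins and Potukuchi [8] found the rate for small $c$ and showed that their formula fails for large $c$. With Simkin [9], they treated general hypergraphs below the uniqueness threshold of the hard-core model on a hypertree. To our knowledge, beyond this range even the existence of the rate was open. The results of [8, 9] are quoted from memory and used only for comparison.

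In this paper we treat the whole critical regime. Let $X$ count the $k$-subsets of $\omega$ that belong to a given symmetric relation, and let $\mu(g)$ be its mean under the intensity $g\nu$. Suppose that the resulting random hypergraph has bounded mean degrees and few short cycles. We prove (Theorem 4.3) that

$$
-\log\mathbb P(X\le m)=\inf_{0\le g\le1}\Big\{\int h(g)\,d\nu+L(m,\mu(g))\Big\}+o(\nu(\mathbb U)),\tag{2}
$$

where $L(m,a)$ is the lower-tail rate of a Poisson variable with mean $a$. In particular, for every $c>0$,

$$
\lim_{N\to\infty}-\frac{\log\mathbb P\big(G(N,c/\sqrt N)\text{ is triangle-free}\big)}{N^{3/2}}
=\min_W\Big\{\frac c2\int h(W)+\frac{c^3}6\,t_{K_3}(W)\Big\},\tag{3}
$$

the minimum being over graphons. The right side of (3) fails to be differentiable at a point $c_*\in(2.15,4.35)$, and the minimizer is constant precisely up to that point (Theorem 5.3).

The main difficulty is that the conditioned process may have several phases, so that its correlations need not decay. We use instead the fact that the optimal control given by the Clark–Ocone formula is a bounded martingale. It must therefore be almost constant on some short time interval near $0$. We show that, at the left end of this interval, all the conditional correlation functions that matter factorize. The control at that moment is the function $g$ in (2).

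Conditioning on a small sample in order to remove correlations goes back to Montanari [15], and Kozma and Samotij [11] used it for lower tails. The martingale structure of the Poisson control appears in Klartag and Lehec [10]. Our matching construction is a weighted semi-random process, in the spirit of the triangle-free process [1].

Section 2 contains the hypotheses and three elementary lemmas. Section 3 proves the factorization, and Section 4 proves (2). Section 5 verifies the hypotheses for random sets and graphs and derives the applications.

## 2. Preliminaries

Let $\mathbb U$ be a Lusin space with a finite measure $\nu$, and put $n:=\nu(\mathbb U)$. Integrals over $\mathbb U^r$ are taken against $\nu^r$, which we abbreviate to $dy$.

A configuration $\sigma$ is a finite family of points of $\mathbb U$, in which repeated points are regarded as distinct. We write $|\sigma|$ for its size, $\sigma^{(r)}$ for its ordered $r$-tuples of distinct points, and $\sigma+y$ for $\sigma$ with the entries of the tuple $y$ added.

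Let $\mathbb P$ be the law of the Poisson random measure on $\mathbb U\times[0,1]$ with intensity $\nu\times dt$, and let $(\mathcal F_t)$ be its filtration. The points with times in $(t,s]$ form the configuration $\omega_{t,s}$. We put $\omega_t:=\omega_{0,t}$ and $\omega:=\omega_1$.

Fix $k\ge2$ and a symmetric measurable function $w:\mathbb U^k\to\{0,1\}$. A *hyperedge* of $\sigma$ is a $k$-subset on which $w=1$. Let $X(\sigma)$ be the number of hyperedges, and set

$$
X:=X(\omega),\qquad T(z;\sigma):=X(\sigma+z)-X(\sigma),\qquad w_j(x):=\int_{\mathbb U^{k-j}}w(x,y)\,dy\quad(x\in\mathbb U^j).
$$

We consider a sequence of triples $(\mathbb U,\nu,w)$ with $n\to\infty$, and assume:

**(H1)** There is a constant $D\ge1$ such that $w_j\le D$ for $1\le j\le k$.

**(H2)** There are positive numbers $\varepsilon\to0$ such that $\int w_j^2\le\varepsilon n$ for $2\le j\le k-1$, and

$$
\int w_2(x_1,x_2)w_2(x_2,x_3)w_2(x_3,x_4)w_2(x_4,x_1)\,dx\le\varepsilon n.
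$$

These hypotheses are in force through Section 4. Constants $C$ and errors $o(n)$ may depend on $k$, $D$ and on parameters declared to be fixed. They are uniform in all other data.

For bounded measurable $g\ge0$, define

$$
I(g):=\int h(g),\qquad \mu(g):=\frac1{k!}\int w\,g^{\otimes k},\qquad \mu_z(g):=\frac1{(k-1)!}\int w(z,y)\,g^{\otimes(k-1)}(y)\,dy.
$$

Then $\int g(z)\mu_z(g)\,dz=k\mu(g)$. For fixed $M$ and $0\le u,u'\le M$, (H1) gives

$$
\mu_z(u)\le M^{k-1}D,\qquad \int|\mu_z(u)-\mu_z(u')|\,dz\le C\int|u-u'|.\tag{4}
$$

For $x,a\ge0$, let

$$
L(x,a):=\sup_{\beta\ge0}\{(1-e^{-\beta})a-\beta x\}=\begin{cases}a\,h(x/a),&x<a,\\0,&x\ge a.\end{cases}\tag{5}
$$

This function is continuous, homogeneous of degree one, nonincreasing in $x$ and 1-Lipschitz in $a$. Also, $L(0,a)=a$.

A *pattern* $\Gamma$ is a finite $k$-uniform hypergraph without isolated vertices. Its weight is

$$
\langle\Gamma\rangle:=\int\prod_{e\in\Gamma}w(x_e)\,dx.
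$$

We say that $\Gamma$ *has a cycle* if its vertex–hyperedge incidence graph does.

**LEMMA 2.1.** *Let $\Gamma$ be a fixed connected pattern.*

(i) *If one variable is held fixed, the integral over the others is at most $C$. In particular, $\langle\Gamma\rangle\le Cn$.*

(ii) *If $\Gamma$ has a cycle, then $\langle\Gamma\rangle\le C\sqrt\varepsilon\,n$.*

**PROOF.** Start from one vertex, or from a connected subpattern. Add the remaining hyperedges in an order in which each meets what is already present, and integrate in the reverse order. By (H1), each added hyperedge contributes a factor at most $D$. This proves (i), and reduces (ii) to finding a connected subpattern of small weight.

If two hyperedges share $j\ge2$ vertices, they form a subpattern of weight $\int w_j^2\le\varepsilon n$. Otherwise take a shortest cycle, with $l\ge3$ hyperedges. Consecutive hyperedges share exactly one vertex, these vertices are distinct, and nonconsecutive hyperedges are disjoint. The weight of the cycle is thus $\operatorname{tr}A^l$, where $A$ is the operator with kernel $w_2$.

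By (H1), $\|A\|\le D$ and $\|A\|_{HS}\le D\sqrt n$. By (H2), $\|A^2\|_{HS}^2\le\varepsilon n$. Hence

$$
\operatorname{tr}A^l\le\|A\|_{HS}\|A^2\|_{HS}\|A\|^{l-3}\le C\sqrt\varepsilon\,n.\qquad\square
$$

A point process $\sigma$ has *correlation functions* $\varrho$ if

$$
\mathbb E\sum_{y\in\sigma^{(r)}}K(y)=\int K\varrho
$$

for all $r$ and all $K\ge0$. If $\varrho\le M^r$ on $\mathbb U^r$, then the expected number of copies of $\Gamma$ in $\sigma$ is at most $C\langle\Gamma\rangle$.

The *star* $S_j$ consists of $j$ hyperedges that share one centre and are otherwise disjoint. Its other $j(k-1)$ vertices are its leaves. Integrating over the centre gives the kernel

$$
K_j(y):=\int\prod_{l=1}^jw(z,y^l)\,dz,\qquad y=(y^1,\dots,y^j)\in\mathbb U^{j(k-1)}.
$$

We denote the Poisson law with mean $a$ by $\mathrm{Po}(a)$.

**LEMMA 2.2.** *Fix $M$. Suppose that, given a $\sigma$-field $\mathcal G$, the process $\sigma$ has correlation functions $\varrho\le M^r$. Let $u$ be a $\mathcal G$-measurable function with $0\le u\le M$ such that, for each fixed $j$,*

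$$
\mathbb E\int K_j\,|\varrho-u^{\otimes j(k-1)}|=o(n).\tag{6}
$$

*Then*

$$
\mathbb E\int d_{TV}\big(\mathrm{Law}(T(z;\sigma)\mid\mathcal G),\,\mathrm{Po}(\mu_z(u))\big)\,dz=o(n).
$$

**PROOF.** The falling factorial $(T(z;\sigma))_j$ counts ordered $j$-tuples of distinct hyperedges through $z$. The tuples that form a star with centre $z$ have conditional expected number

$$
((k-1)!)^{-j}\int\prod_{l=1}^jw(z,y^l)\,\varrho(y)\,dy.
$$

Replacing $\varrho$ by $u^{\otimes j(k-1)}$ turns this into $\mu_z(u)^j$. Every other tuple forms a pattern with a cycle. Therefore (6) and Lemma 2.1 give

$$
\mathbb E\int\big|\mathbb E[(T(z;\sigma))_j\mid\mathcal G]-\mu_z(u)^j\big|\,dz=o(n).
$$

For every $\gamma>0$ there are $j_0$ and $\gamma'>0$ with the following property. If $a\le M^{k-1}D$ and the first $j_0$ factorial moments of a law on the nonnegative integers are within $\gamma'$ of those of $\mathrm{Po}(a)$, then the two laws are within $\gamma$ in total variation. Indeed, a sequence of counterexamples would contradict the method of moments along a subsequence on which $a$ converges. Markov's inequality completes the proof. $\square$

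**LEMMA 2.3.** *Let $0<\gamma\le1$, and let $A,B$ be measurable sets of configurations. If every element of $B$ can be turned into an element of $A$ by deleting at most $\gamma n$ points, then*

$$
\mathbb P(B)\le(e/\gamma)^{\gamma n}\,\mathbb P(A).
$$

**PROOF.** Take a union bound over the deleted set and apply the multivariate Mecke formula ([12], Theorem 4.4). This gives

$$
\mathbb P(B)\le\mathbb P(A)\sum_{i\le\gamma n}\frac{n^i}{i!}\le\mathbb P(A)\,\gamma^{-\gamma n}e^{\gamma n}.\qquad\square
$$

We write $R(\mathbb Q\|\mathbb P)$ for relative entropy and recall the standard inequality

$$
\mathbb Q(B)\log\frac1{\mathbb P(B)}\le R(\mathbb Q\|\mathbb P)+\log2.\tag{7}
$$

## 3. Clark–Ocone formula and factorization

For $M\ge1$, let $\mathscr A_M$ be the class of bounded measurable functions $f\ge0$ on configurations such that $\mathbb Ef(\omega)>0$ and

$$
f(\sigma+z)\le Mf(\sigma)\quad\text{for all }\sigma,z.
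$$

The indicator of a decreasing event of positive probability belongs to $\mathscr A_1$. For $f\in\mathscr A_M$ and $y\in\mathbb U^r$, define

$$
d\mathbb Q:=\frac{f(\omega)}{\mathbb Ef(\omega)}\,d\mathbb P,\qquad f_t(\sigma):=\mathbb Ef(\sigma+\omega_{t,1}),\qquad \rho_t(y):=\frac{f_t(\omega_t+y)}{f_t(\omega_t)},
$$

with $0/0=0$. Then $0\le\rho_t(y)\le M^r$.

**LEMMA 3.1.** (i) *For each tuple $x$, the process $\rho_t(x)$ is a $\mathbb Q$-martingale.*

(ii) *Let $t<s$, let $K$ be a bounded $\mathcal F_t$-measurable kernel on $\mathbb U^r$, and let $x$ be a tuple, possibly empty. Then*

$$
\mathbb E^{\mathbb Q}\Big[\rho_s(x)\sum_{y\in\omega_{t,s}^{(r)}}K(y)\,\Big|\,\mathcal F_t\Big]=(s-t)^r\int K(y)\rho_t(x,y)\,dy.\tag{8}
$$

*In particular, given $\mathcal F_t$, the process $\omega_{t,s}$ has correlation functions $(s-t)^r\rho_t$.*

(iii) *We have*

$$
R(\mathbb Q\|\mathbb P)=\mathbb E^{\mathbb Q}\int_0^1\!\!\int h(\rho_t(z))\,dz\,dt.\tag{9}
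$$

**PROOF.** The density of $\mathbb Q$ on $\mathcal F_s$ is proportional to $f_s(\omega_s)$. Moreover, $f_s(\omega_s)\rho_s(x)=f_s(\omega_s+x)$, even when $f_s(\omega_s)=0$. Hence the left side of (8) equals

$$
\frac1{f_t(\omega_t)}\,\mathbb E\Big[f_s(\omega_s+x)\sum_{y\in\omega_{t,s}^{(r)}}K(y)\,\Big|\,\mathcal F_t\Big].
$$

The Mecke formula gives (8). The same computation with $r=0$ gives (i).

For (iii) we use Proposition 4.2 of [17], a consequence of the Clark–Ocone formula, together with the entropy identity in the proof of Theorem 4.4 there. They state the following. If $F$ is bounded above and away from zero, then the measure $F\,d\mathbb P/\mathbb EF$ has intensity

$$
\phi_t(z)=\frac{\mathbb E[F(\omega+z)\mid\mathcal F_{t-}]}{\mathbb E[F(\omega)\mid\mathcal F_{t-}]},
$$

and its relative entropy is the mean of $\iint h(\phi)$ under this measure. The assumption in [17] that $\nu$ is infinite is met by adjoining to $\mathbb U$ a component that $F$ ignores.

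Apply this to $F=f+b$ and let $b\downarrow0$. The intensities stay in $[0,M]$, so bounded convergence yields (9). $\square$

We now prove the factorization on which the paper rests.

**THEOREM 3.2.** *Fix $M\ge1$ and $\delta\in(0,1/4)$. For each $f\in\mathscr A_M$ there is a deterministic time $t\in[\delta,2\delta)$ such that, for every fixed $j$ and $r=j(k-1)$,*

$$
\mathbb E^{\mathbb Q}\int K_j(y)\Big|\rho_t(y)-\prod_{i=1}^r\rho_t(y_i)\Big|\,dy=o(n).\tag{10}
$$

**PROOF.** Put $J:=\lceil\log(1/\varepsilon)\rceil$ and $\tau:=\delta/J$. Martingale increments are orthogonal, and $0\le\rho_t(x)\le M$ for $x\in\mathbb U$. So one of the times $t=\delta+i\tau$, $0\le i<J$, satisfies

$$
\int\mathbb E^{\mathbb Q}\big(\rho_{t+\tau}(x)-\rho_t(x)\big)^2\,dx\le\frac{M^2n}J.\tag{11}
$$

Fix this $t$. By telescoping, the absolute value in (10) is at most

$$
C\sum_{i<r}\big|\rho_t(y_i,\dots,y_r)-\rho_t(y_i)\rho_t(y_{i+1},\dots,y_r)\big|.
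$$

Consider one term. Write $x=y_i$, $y'=(y_{i+1},\dots,y_r)$ and $q=r-i$. Let $K(x,y')$ be the integral of $K_j$ over $y_1,\dots,y_{i-1}$, and put

$$
\Delta(x,y'):=\rho_t(x,y')-\rho_t(x)\rho_t(y'),\qquad U_x:=\sum_{y'\in\omega_{t,t+\tau}^{(q)}}K(x,y')\operatorname{sgn}\Delta(x,y').
$$

Applying (8) once with the point $x$ and once with the empty tuple, we obtain

$$
\tau^q\int K(x,y')|\Delta(x,y')|\,dy'=\mathbb E^{\mathbb Q}\big[(\rho_{t+\tau}(x)-\rho_t(x))U_x\mid\mathcal F_t\big].\tag{12}
$$

Expand $U_x^2$ as a sum over pairs of $q$-tuples, and integrate over $x$. By (8), the pairs with exactly $l$ common points contribute at most $C\tau^{2q-l}$ times a bounded sum of pattern weights.

Each of these patterns consists of two copies of $S_j$ with different centres, glued at the leaf $x$ and at $l$ further leaves. It is connected, and it has a cycle when $l\ge1$. Lemma 2.1 therefore gives

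$$
\int\mathbb E^{\mathbb Q}U_x^2\,dx\le Cn\big(\tau^{2q}+\tau^q\sqrt\varepsilon\big)\le Cn\tau^{2q},
$$

because $\sqrt\varepsilon\,\tau^{-q}\to0$. By (11), (12) and the Cauchy–Schwarz inequality,

$$
\mathbb E^{\mathbb Q}\int K|\Delta|\le Cn/\sqrt J=o(n).\qquad\square
$$

## 4. Variational representation formula for lower tails

We first bound from below the cost of any tilt in $\mathscr A_M$.

**PROPOSITION 4.1.** *Fix $M\ge1$ and $\delta\in(0,1/4)$. Let $f\in\mathscr A_M$, take $t$ from Theorem 3.2, and put $g(z):=\rho_t(z)$. Then*

$$
R(\mathbb Q\|\mathbb P)\ge\mathbb E^{\mathbb Q}\Big[I(g)+L\big(\mathbb E^{\mathbb Q}[X\mid\mathcal F_t],\,\mu(g)\big)\Big]-C\delta n-o(n),\tag{13}
$$

*where $C$ does not depend on $\delta$.*

**PROOF.** Write $\mathbb E_t$ for $\mathbb E^{\mathbb Q}[\,\cdot\mid\mathcal F_t]$. For $s>t$, put

$$
T_s(z):=T(z;\omega_{t,s}),\qquad a_s(z):=(s-t)^{k-1}\mu_z(g).
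$$

Let $d_s(z)$ be the total variation distance between $\mathrm{Po}(a_s(z))$ and the law of $T_s(z)$ given $\mathcal F_t$. By Theorem 3.2 and Lemma 2.2, applied with $u=(s-t)g$,

$$
\mathbb E^{\mathbb Q}\int_t^1\!\!\int d_s(z)\,dz\,ds=o(n).\tag{14}
$$

Let $\beta\ge0$ and $\theta=1-e^{-\beta}$. When $g(z)>0$, use the inequality $h(x)\ge xb-e^b+1$ with

$$
x=\rho_s(z),\qquad b=\log g(z)+\theta a_s(z)-\beta T_s(z).
$$

We have $\mathbb E_t\rho_s(z)=g(z)$ and $\mathbb E_te^{-\beta T_s(z)}\le e^{-\theta a_s(z)}+d_s(z)$. Hence

$$
\mathbb E_th(\rho_s(z))+\beta\,\mathbb E_t[\rho_s(z)T_s(z)]\ge h(g(z))+\theta g(z)a_s(z)-Cd_s(z),\tag{15}
$$

with $C$ independent of $\beta$. If $g(z)=0$, then $\rho_s(z)=0$ almost surely, and (15) still holds.

By (8),

$$
\int_t^1\!\!\int\mathbb E_t[\rho_s(z)T_s(z)]\,dz\,ds=\frac{(1-t)^k}{k!}\int w\rho_t=\mathbb E_tX(\omega_{t,1})\le\mathbb E_tX.
$$

Also $\int_t^1\!\int g\,a_s\,dz\,ds=(1-t)^k\mu(g)$. Since $I(g)$ and $\mu(g)$ are at most $Cn$, integrating (15) yields

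$$
\mathbb E_t\int_t^1\!\!\int h(\rho_s(z))\,dz\,ds\ge I(g)+\theta\mu(g)-\beta\,\mathbb E_tX-C\delta n-C\int_t^1\!\!\int d_s(z)\,dz\,ds.
$$

Take the supremum over rational $\beta$, and then the expectation. The result follows from (5), (9) and (14). $\square$

Next we construct controls that attain this cost.

**PROPOSITION 4.2.** *Fix $B\ge1$ and $\gamma>0$. For every measurable $g$ with $0\le g\le B$ and every $\zeta\in[0,1]$, there is a law $\mathbb Q$ such that*

$$
R(\mathbb Q\|\mathbb P)\le I(g)+h(\zeta)\mu(g)+o(n),
$$

$$
\mathbb E^{\mathbb Q}X\le\zeta\mu(g)+\gamma n+o(n),\qquad \mathbb E^{\mathbb Q}|\omega|=\int g+o(n).
$$

*Under $\mathbb Q$, the variances of $X$ and $|\omega|$ are at most $Cn$, and the correlation functions of $\omega$ are at most $C^r$.*

**PROOF.** Fix an integer $J$, to be chosen in Step 4. Put

$$
\tau=1/J,\qquad t_i=i\tau,\qquad b_i(z)=t_i^{k-1}\mu_z(g),\qquad M=B\exp(B^{k-1}D).
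$$

Under $\mathbb Q$, conditionally on $\mathcal F_{t_i}$, let the points in the step $(t_i,t_{i+1}]$ be Poisson with intensity

$$
\phi_i(z):=g(z)\,e^{(1-\zeta)b_i(z)}\,\zeta^{T_i(z)}\le M,\qquad T_i(z):=T(z;\omega_{t_i}),\tag{16}
$$

where $0^0=1$. Then $R(\mathbb Q\|\mathbb P)=\tau\sum_{i<J}\int\mathbb E^{\mathbb Q}h(\phi_i(z))\,dz$.

If $T_i(z)$ had exactly the law $\mathrm{Po}(b_i(z))$, we would have

$$
\mathbb E\phi_i=g,\qquad \mathbb E[\phi_iT_i]=\zeta gb_i,\qquad \mathbb Eh(\phi_i)=h(g)+h(\zeta)gb_i.\tag{17}
$$

We show that these identities hold asymptotically.

*(Step 1): Locality.* Take a Poisson process $\xi$ on $\mathbb U\times[0,1]\times[0,M]$ with intensity $\nu\times dt\times dv$. Accept a point $(z,s,v)$ with $s\in(t_i,t_{i+1}]$ if $v\le\phi_i(z)$. The accepted points have law $\mathbb Q$, so the correlation functions are at most $M^r$.

Call two points adjacent if they lie in a common hyperedge of $\xi$. By induction on the step, the status of a point is determined by the marked ball of radius $J$ around it.

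Consequently, adding a point to $\xi$ changes $X$ and $|\omega|$ by at most one plus a constant times the number of hyperedges within distance $J+1$ of it. The second moment of this number is bounded, by Lemma 2.1(i). The Poincaré inequality for Poisson processes ([12], Theorem 18.7) gives the variance bounds.

*(Step 2): Factorization.* Let $\varrho_i$ denote the correlation functions of $\omega_{t_i}$. The one-point function is

$$
u_i=\tau\sum_{l<i}\mathbb E^{\mathbb Q}\phi_l.
$$

By the Mecke formula, $\varrho_i(y_1,\dots,y_r)$ is the probability that all the added points $y_l$ are accepted in $\xi+y$, integrated over their marks in $[0,t_i]\times[0,M]$.

Let $\xi^*$ be a Poisson process with $r$ times the intensity of $\xi$. Colour its points independently and uniformly with $r$ colours. The colour classes $\xi^1,\dots,\xi^r$ are independent copies of $\xi$. Let $E(y)$ be the event that two of the points $y_l$ are within distance $2J$ in $\xi^*+y$.

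Condition on the uncoloured process $\xi^*$, outside $E(y)$. The balls of radius $J$ around the $y_l$ are then disjoint. Hence the statuses of the $y_l$ in $\xi^1+y$ are conditionally independent. They have the same conditional joint law as the statuses of $y_l$ in $\xi^l+y_l$, for $1\le l\le r$. The latter are independent without any conditioning. Therefore

$$
\Big|\varrho_i(y)-\prod_lu_i(y_l)\Big|\le M^r\Pr(E(y)).
$$

Take $r=j(k-1)$ and bound $\Pr(E(y))$ by the expected number of connecting paths. Then $\int K_j(y)\Pr(E(y))\,dy$ is at most a bounded sum of pattern weights, up to a constant. Each pattern is a star together with a path that joins two leaves and avoids the centre, so it has a cycle. By Lemma 2.1(ii), condition (6) holds for $\omega_{t_i}$ and $u_i$.

*(Step 3): Induction.* We claim that, for each $i$,

$$
\int d_{TV}\big(\mathrm{Law}(T_i(z)),\,\mathrm{Po}(b_i(z))\big)\,dz=o(n).\tag{18}
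$$

This is trivial for $i=0$. If it holds for all smaller indices, the first identity in (17) gives $\int|u_i-t_ig|=o(n)$. By (4), it follows that $\int|\mu_z(u_i)-b_i(z)|\,dz=o(n)$. Step 2 and Lemma 2.2 now give (18), since $d_{TV}(\mathrm{Po}(a),\mathrm{Po}(a'))\le|a-a'|$.

*(Step 4): Conclusion.* The variables $\phi_i$ and $h(\phi_i)$ are bounded, and $\mathbb E^{\mathbb Q}T_i(z)^2\le C$ by Lemma 2.1(i). So (18) implies all three identities in (17), with errors $o(n)$ in $L^1(\nu)$. Moreover,

$$
\tau\sum_{i<J}\int gb_i=k\mu(g)\,\tau\sum_{i<J}t_i^{k-1}\le\mu(g).
$$

This proves the assertions about the entropy and about $|\omega|$.

The hyperedges having exactly one point in their latest step have expected number

$$
\tau\sum_{i<J}\int\mathbb E^{\mathbb Q}[\phi_iT_i]\le\zeta\mu(g)+o(n).
$$

Every other hyperedge has two points in the same step. The expected number of such hyperedges in $\xi$ is at most $C'\tau n$, with $C'$ independent of $J$. Choose $J$ so that $C'\tau\le\gamma$. $\square$

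The two propositions combine to give the main result.

**THEOREM 4.3.** *Assume* (H1) *and* (H2). *Uniformly in $m\ge0$,*

$$
-\log\mathbb P(X\le m)=\inf_{0\le g\le1}\big\{I(g)+L(m,\mu(g))\big\}+o(n).\tag{19}
$$

*For each fixed $\beta\ge0$,*

$$
-\log\mathbb Ee^{-\beta X}=\inf_{0\le g\le1}\big\{I(g)+(1-e^{-\beta})\mu(g)\big\}+o(n).\tag{20}
$$

**PROOF.** Denote the infimum in (19) by $\Psi(m)$. Taking $g=0$ shows that $\Psi(m)\le n$.

*(Lower bound)* Apply Proposition 4.1 to $f=1_{\{X\le m\}}\in\mathscr A_1$. Here $R(\mathbb Q\|\mathbb P)=-\log\mathbb P(X\le m)$ and $X\le m$ almost surely under $\mathbb Q$. Thus

$$
-\log\mathbb P(X\le m)\ge\Psi(m)-C\delta n-o(n),
$$

and $\delta$ is arbitrary.

For (20), take $f=e^{-\beta X}$. Then $-\log\mathbb Ef=R(\mathbb Q\|\mathbb P)+\beta\,\mathbb E^{\mathbb Q}X$. Combine (13) with the inequality $L(x,a)+\beta x\ge(1-e^{-\beta})a$.

*(Upper bound)* Choose $g$ within $1$ of the infimum in (19). Put $\zeta=\min(1,m/\mu(g))$, with $\zeta=1$ if $\mu(g)=0$. Then $\zeta\mu(g)\le m$ and $h(\zeta)\mu(g)=L(m,\mu(g))$.

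Under the law of Proposition 4.2, Chebyshev's inequality gives $X\le m+2\gamma n$ with probability $1-o(1)$. By (7),

$$
-\log\mathbb P(X\le m+2\gamma n)\le\Psi(m)+o(n).
$$

Deleting a point of a hyperedge lowers $X$ by at least one. So Lemma 2.3 gives, for $\gamma\le1/3$,

$$
-\log\mathbb P(X\le m)\le\Psi(m)+3\gamma n\log\frac e{3\gamma}+o(n).
$$

Let $\gamma\downarrow0$.

For (20), use Proposition 4.2 with $\zeta=e^{-\beta}$. Jensen's inequality gives $-\log\mathbb Ee^{-\beta X}\le R(\mathbb Q\|\mathbb P)+\beta\,\mathbb E^{\mathbb Q}X$, and $h(\zeta)+\beta\zeta=1-e^{-\beta}$. $\square$

**REMARK 4.4.** A deterministic control in (1) gives the coefficient $\beta$ in (20), instead of $1-e^{-\beta}$. Thus feedback is needed in general, but the explicit feedback (16) suffices.

## 5. (H1)–(H2) and random graphs

Let $\mathcal H$ be a $k$-uniform hypergraph on a finite set $V$, with $k\ge3$. Let $\Delta_j$ be the largest number of hyperedges containing a given $j$-set. Denote by $V_p$ the binomial random subset of $V$, and by $X(V_p)$ the number of hyperedges it contains.

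**THEOREM 5.1.** *Suppose that $p\to0$, $p|V|\to\infty$, and*

$$
\Delta_1p^{k-1}=O(1),\qquad \Delta_jp^{k-j}\to0\quad(2\le j\le k-1).\tag{21}
$$

*Then, uniformly in $m\ge0$,*

$$
-\log\Pr(X(V_p)\le m)=\min_{g:V\to[0,1]}\Big\{p\sum_{v\in V}h(g_v)+L\Big(m,\,p^k\sum_{e\in\mathcal H}\prod_{v\in e}g_v\Big)\Big\}+o(p|V|).
$$

**PROOF.** Take $\mathbb U=V$, give each point the mass $\lambda=p/(1-p)$, and let $w$ be the indicator of $\mathcal H$. Then $w_j\le(k-j)!\,\Delta_j\lambda^{k-j}$, so (H1) holds. For $2\le j\le k-1$,

$$
\int w_j^2\le Dn\sup w_j=o(n).
$$

The four-fold integral in (H2) is at most $D^2\int w_2^2=o(n)$. Thus (H2) holds as well.

Call $\omega$ *simple* if it has no repeated point. This event has probability $e^{-o(n)}$, and conditionally on it, $\omega$ has the law of $V_p$. On the other hand, the support of $\omega$ is a binomial set of density $1-e^{-\lambda}\ge p$. Hence

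$$
\mathbb P(X\le m)\le\Pr(X(V_p)\le m)\le e^{o(n)}\,\mathbb P(X\le m).
$$

Apply Theorem 4.3. Replacing $\lambda$ by $p$ changes the infimum by $o(n)$. $\square$

For example, (21) holds for $k$-term arithmetic progressions in $\{1,\dots,N\}$ with $p=cN^{-1/(k-1)}$, for every $c>0$. Indeed, $\Delta_1=O(N)$ and $\Delta_2=O(1)$.

We turn to graphs. Let $H$ have $v$ vertices and $k$ edges, and put $m_2=(k-1)/(v-2)$. Assume that $H$ contains a cycle and is *strictly 2-balanced*. This means that every proper subgraph with $v'\ge3$ vertices and $j$ edges satisfies $(j-1)/(v'-2)<m_2$. Cliques and cycles are examples, and $m_2>1$ always holds.

For a bounded symmetric kernel $W$ on $[0,1]^2$, put

$$
t_H(W):=\int\prod_{ab\in E(H)}W(x_a,x_b)\,dx,\qquad \|W\|_\square:=\sup_{S,S'}\Big|\int_{S\times S'}W\Big|.
$$

A graphon is such a kernel with values in $[0,1]$. The cut distance is the distance in $\|\cdot\|_\square$, minimized over measure-preserving relabellings. For this distance, the space of graphons is compact, $t_H$ is continuous, and $\int h(W)$ is lower semicontinuous (see [13] and [4]). We identify a weighted graph on $N$ vertices with the corresponding step kernel.

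Fix $c>0$ and $\eta\in[0,1]$, and define

$$
p:=cN^{-1/m_2},\qquad \alpha:=\frac{2c^{k-1}}{|\mathrm{Aut}\,H|},\qquad \Phi(W):=\int h(W)+\alpha L(\eta,t_H(W)).
$$

Let $X_H$ be the number of copies of $H$ in $G=G(N,p)$.

**THEOREM 5.2.** (i) *We have*

$$
\lim_{N\to\infty}-\frac2{pN^2}\log\Pr(X_H\le\eta\,\mathbb EX_H)=\min_W\Phi(W),
$$

*where the minimum is over graphons.*

(ii) *Conditionally on $X_H\le\eta\,\mathbb EX_H$, the cut distance from $G/p$ to the set of minimizers of $\Phi$ tends to zero in probability.*

(iii) *Let $G_{N,n}$ be a uniform graph with $N$ vertices and $n\sim pN^2/2$ edges. Then*

$$
\lim_{N\to\infty}-\frac1n\log\Pr(G_{N,n}\text{ is }H\text{-free})=\inf_W\Big\{\int W\log W+\alpha\,t_H(W)\Big\},
$$

*where $W$ runs over bounded nonnegative symmetric kernels with $\int W=1$.*

**PROOF.** (i) Let $V$ be the edge set of $K_N$, and let $\mathcal H$ consist of the copies of $H$. Then $\Delta_1p^{k-1}=O(N^{v-2}p^{k-1})=O(1)$.

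Consider $j$ edges that lie in a copy of $H$ and span $v'$ vertices, where $2\le j<k$. They lie in $O(N^{v-v'})$ copies, and

$$
N^{v-v'}p^{k-j}=O\big(N^{-(v'-2)+(j-1)/m_2}\big)=o(1).
$$

So (21) holds.

Let $W_g$ be the step kernel of $g$, set equal to $1$ on the diagonal blocks. We have $n\sim pN^2/2$ and, uniformly over $g$ with any fixed bound,

$$
I(g)/n=\int h(W_g)+o(1),\qquad \mu(g)/n=\alpha\,t_H(W_g)+o(1).\tag{22}
$$

Every bounded kernel is the $L^1$ limit of its block averages, and $\mathbb EX_H\sim\alpha n$. Hence Theorem 5.1 gives (i).

(ii) Apply Proposition 4.1 to the indicator of the decreasing event

$$
\{X\le\eta\,\mathbb EX_H,\ \omega\text{ is simple}\}.
$$

Under $\mathbb Q$, the configuration $\omega$ is the conditioned graph. By (i), (13) and (22),

$$
\mathbb E^{\mathbb Q}\Phi(W_g)\le\min\Phi+C\delta+o(1).\tag{23}
$$

Given $\omega$, the graph $\omega_t$ retains each edge independently with probability $t\ge\delta$. Apply Hoeffding's inequality and a union bound over the $4^N$ pairs of vertex sets. Since $\mathbb E^{\mathbb Q}|\omega|\le n$ and $m_2>1$, this gives

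$$
\mathbb E^{\mathbb Q}\Big\|\frac\omega\lambda-\frac{\omega_t}{t\lambda}\Big\|_\square\le\frac C\delta\sqrt{N/n}=o(1).
$$

By (8), $\mathbb E^{\mathbb Q}[\omega/\lambda\mid\mathcal F_t]=\omega_t/\lambda+(1-t)g$. Conditional Jensen's inequality therefore gives

$$
(1-t)\,\mathbb E^{\mathbb Q}\|W_g-\omega_t/(t\lambda)\|_\square=o(1).
$$

Consequently $\mathbb E^{\mathbb Q}\|\omega/p-W_g\|_\square=o(1)$.

By compactness, a graphon at which $\Phi$ is close to its minimum is close to a minimizer. Apply Markov's inequality to (23), and let $\delta\downarrow0$.

(iii) Now give each edge of $K_N$ the mass $\lambda=n/\binom N2$. Hypotheses (H1), (H2) and (22) still hold. The event that $\omega$ is simple and has $n$ points has probability $e^{-o(n)}$. It therefore suffices to estimate the probability of

$$
A:=\{X=0,\ |\omega|=n,\ \omega\text{ is simple}\}.
$$

Fix $K>0$, and take $f=1_{\{X=0\}}e^{-K||\omega|-n|}\in\mathscr A_{e^K}$. Then

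$$
-\log\mathbb P(A)\ge-\log\mathbb Ef=R(\mathbb Q\|\mathbb P)+K\,\mathbb E^{\mathbb Q}\big||\omega|-n\big|.
$$

By (8), $\mathbb E^{\mathbb Q}[|\omega|\mid\mathcal F_t]=|\omega_t|+(1-t)\int g$, and $\mathbb E^{\mathbb Q}|\omega_t|\le C\delta n$. Use (13) and (22), and let $\delta\downarrow0$. We obtain

$$
\liminf_{N\to\infty}-\frac1n\log\mathbb P(A)\ge\inf_{W\ge0\text{ bounded}}\Big\{\int h(W)+\alpha\,t_H(W)+K\Big|\int W-1\Big|\Big\}.
$$

The infimum is at most $\alpha$, so near-minimizers satisfy $\int W=1+O(1/K)$. Normalizing them to have integral one changes the first two terms by $O(1/K)$. Letting $K\to\infty$ gives the lower bound in (iii).

Conversely, let $W$ be bounded with $\int W=1$. Apply Proposition 4.2 with $\zeta=0$ to the block averages of $(1+4\gamma)W$. With probability tending to one, $X\le2\gamma n$ and $|\omega|=(1+4\gamma+o(1))n$. The expected number of repeated points is $O(\lambda n)=o(n)$.

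Thus, with probability tending to one, deleting at most $5\gamma n$ points produces an element of $A$. Apply (7), Lemma 2.3 and (22), and let $\gamma\downarrow0$. $\square$

Taking $H=K_3$ and $\eta=0$ in (i) gives (3). Denote the limit in (3) by $r(c)$. Let $x=x(c)>0$ solve $xe^{x^2}=c$, and put

$$
r_0(c):=\frac c2-\frac x2-\frac{x^3}3.
$$

This is the best value over constant graphons, and it agrees with the small-$c$ formula of [8]. For bounded symmetric $U\ge0$, define

$$
\mathcal N(U):=3\int U-2-t_{K_3}(U),\qquad \kappa:=\inf_{\mathcal N(U)>0}\frac{3\int h(U)}{\mathcal N(U)},\qquad c_*:=\sqrt\kappa\,e^\kappa.
$$

**THEOREM 5.3.** *We have $2.15<c_*<4.35$, and:*

(i) *For $c<c_*$, the unique minimizer in (3) is the constant $x/c$, and $r(c)=r_0(c)$.*

(ii) *For $c>c_*$, no minimizer is constant, and $r(c)<r_0(c)$.*

(iii) *At $c=c_*$ there are both a constant and a nonconstant minimizer, and $r$ is not differentiable.*

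**PROOF.** Substituting $cW=xU$ in (3) gives

$$
r(c)-r_0(c)=\frac x2\min_{0\le U\le B}\Big\{\int h(U)-\frac{x^2}3\mathcal N(U)\Big\},\qquad B:=e^{x^2}.\tag{24}
$$

Replacing $W$ by $\min(W,1)$ does not increase either term in (3). So the minimum in (24) is unchanged if $U$ ranges over all bounded nonnegative symmetric kernels. Assertions (i) and (ii) follow from the definition of $\kappa$, since $U=1$ is the only minimizer among constants.

Suppose that $0\le U\le B$, that $U\ne1$, and that the bracket in (24) is nonpositive. Put $Y=U-1$, and let $\ell\ge0$ be minus the bottom of the spectrum of the operator with kernel $Y$. Then

$$
\mathcal N(U)=-3\int\Big(\int Y(a,b)\,db\Big)^2da-t_{K_3}(Y)\le\ell\,\|Y\|_2^2.
$$

Bernstein's elementary bound for $h$ gives $h(U)\ge3Y^2/(2(B+2))$. Consequently,

$$
\|Y\|_2\ge\ell\ge\frac9{2x^2(B+2)}.\tag{25}
$$

If $B\ge2$, write $Y=(B/2-1)+(U-B/2)$. The first kernel is positive semidefinite and the second has norm at most $B/2$, so $\ell\le B/2$. Hence (25) forces $x^2B(B+2)\ge9$. At $x^2=0.85$ we have $B>2$ and $x^2B(B+2)<8.7$. It follows that $\kappa\ge0.85$ and $c_*>2.15$.

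For the other bound, take $U=3.77$ across a balanced bipartition and $U=0$ inside the parts. This gives $\kappa<1.327$ and $c_*<4.35$.

Finally, let $x^2\downarrow\kappa$ and choose minimizers $U_x$ in (24). By (25), the quantities $\int h(U_x)$, and hence $\mathcal N(U_x)$, stay bounded away from zero. Any subsequential limit $U_*$ in cut distance satisfies

$$
\mathcal N(U_*)>0,\qquad \int h(U_*)\le\frac\kappa3\mathcal N(U_*).
$$

Thus $U_*$ is a nonconstant minimizer at $c_*$. Using it in (24), we find that

$$
r(c)-r_0(c)\le-\frac x6(x^2-\kappa)\mathcal N(U_*)\qquad(c>c_*),
$$

whereas $r=r_0$ for $c\le c_*$. Since $x'(c)>0$, this proves (iii). $\square$

**REMARK 5.4.** We do not determine the exact value of $c_*$, or the minimizers for $c>c_*$. These are now deterministic questions about graphons, closely related to the variational problem studied by Zhao [16].
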